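\documentclass[12pt,leqno]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem*{THA}{Theorem 1}
\newtheorem*{THB}{Theorem 2}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Claim}[Theorem]{Claim}
\numberwithin{equation}{section}

\DeclareMathOperator{\mdim}{mdim}
\DeclareMathOperator{\widim}{widim}
\DeclareMathOperator{\ocap}{cap}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\sel}{sel}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\Inv}{Inv}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}

\begin{document}

\title[Universal spaces for mean dimension]
{Universal spaces for mean dimension\\ and the embedding problem}
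\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be $\Z^k$ or, more generally, a countably infinite amenable group with no nontrivial finite normal subgroup. We prove that for every $D>0$ there is a single $G$-action of mean dimension $D$ in which every $G$-action of mean dimension less than $D$ embeds. We also prove that every $G$-action of mean dimension less than $m/2$ embeds in the product of the shift on $([0,1]^m)^G$ with a fixed system of arbitrarily small mean dimension. Neither result assumes anything about periodic points, markers or Rokhlin towers. Thus the Lindenstrauss--Tsukamoto conjecture, which is false as stated, becomes true after an arbitrarily small enlargement of the target. Lastly, we show that the strict inequality in the first theorem, and the constant $1/2$ and the hypothesis on $G$ in the second, cannot be relaxed.
\end{abstract}
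\maketitle

\section{Introduction}

Covering dimension has universal spaces: the $n$-dimensional Menger compactum contains every compact metric space of dimension at most $n$ \cite{Eng}. This article establishes a counterpart for the mean dimension of Gromov \cite{Gro} and Lindenstrauss--Weiss \cite{LW}.

Let $G$ be a countably infinite amenable group. A \textbf{system} is a nonempty compact metric space $X$ with an action of $G$ by homeomorphisms. An \textbf{embedding} is a continuous equivariant injection, and a \textbf{factor map} is a continuous equivariant surjection. The \textbf{cubical shift} $\mathcal S_m$ is the space $([0,1]^m)^G$ with the action $(gy)_h=y_{hg}$. It has mean dimension $m$. The continuous equivariant maps $X\to\mathcal S_m$ are the maps $I_f(x)=(f(gx))_{g\in G}$ with $f\in C(X,[0,1]^m)$.

\begin{Problem}\label{problem}
Given $D>0$, is there a system of finite mean dimension containing all systems of mean dimension less than $D$? How small can it be, and how close to a cubical shift?
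\end{Problem}

We first review the known results, which take a cubical shift as the target. Lindenstrauss \cite{Lin} embedded minimal $\Z$-actions of mean dimension less than $m/36$ in $\mathcal S_m$. Gutman and Tsukamoto \cite{GT20} reached the bound $m/2$, which is optimal by an example of Lindenstrauss and Tsukamoto \cite{LT}. For $\Z^k$-actions, Gutman, Qiao and Szab\'o \cite[Theorem 2]{GQS} showed that if $\mdim(X)<m/2$ and $X$ has a factor $Y$ of finite Rokhlin dimension $r$, then $X$ embeds in $\mathcal S_{(r+1)m}\times Y$. Embeddings in $\mathcal S_m$ itself were obtained by Gutman, Qiao and Tsukamoto \cite{GQT} for $\Z^k$-actions with the marker property, and by Naryshkin \cite{Nar} for free actions of amenable groups with the uniform Rokhlin property and comparison; see also \cite{GL}.

All these theorems require a free action which is swept out by towers. Lindenstrauss and Tsukamoto \cite[Conjecture 1.2]{LT} conjectured that an arbitrary $\Z$-action with $\mdim(X)<m/2$ embeds in $\mathcal S_m$ if its sets of periodic points are small enough. A version for $\Z^k$ appears in \cite{GQS,GQT}. Dranishnikov and Levin \cite{DL} disproved the conjecture with a free $\Z$-action of mean dimension zero which embeds in no cubical shift. Meyerovitch \cite{Mey} then introduced a larger invariant, the dynamical dimension, and Shi \cite{Shi} proved that a $\Z$-action of dynamical dimension less than $m/2$ embeds in $\mathcal S_m$. The dynamical dimension can be infinite when the mean dimension is zero, so this leaves Problem \ref{problem} open.

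We keep the invariant and change the target. It turns out that mean dimension is then the only obstruction.

\begin{THA}
Let $G$ be a countably infinite amenable group with no nontrivial finite normal subgroup, and let $D>0$. There is a system $\mathcal U_D$ with $\mdim(\mathcal U_D)=D$ such that every system $X$ with $\mdim(X)<D$ embeds in $\mathcal U_D$.
\end{THA}

We are not aware of an earlier system of finite mean dimension containing even all free $\Z$-actions of mean dimension zero. Our second theorem says that cubical shifts fail to be universal only by an arbitrarily small amount of mean dimension.

\begin{THB}
Let $G$ be as in Theorem 1, let $m\in\N$ and $\eta>0$, and let $X$ be a system with $\mdim(X)<m/2$. There is a factor map $\pi:X\to Y$ with $\mdim(Y)<\eta$ such that
\[
\{f\in C(X,[0,1]^m): I_f\times\pi\text{ is an embedding}\}
\]
is a dense $G_\delta$ subset of $C(X,[0,1]^m)$.
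\end{THB}

\begin{Corollary}\label{cor}
For $G$, $m$ and $\eta$ as above, every system of mean dimension less than $m/2$ embeds in $\mathcal S_m\times\mathcal U_\eta$.
\end{Corollary}

Compared with \cite[Theorem 2]{GQS}, Theorem 2 has no hypothesis on Rokhlin dimension and no factor $r+1$, and it controls the size of $Y$. It applies to actions with arbitrary stabilizers and to the example of \cite{DL}. It also applies to free minimal actions, for which the uniform Rokhlin property is not known in general (see \cite{GL}).

Both theorems rest on a Rokhlin lemma valid for every action, Theorem \ref{tower}. A tower need not cover most of the space, since it cannot cover a fixed point. We show that it can always be chosen so that the uncovered part has small mean dimension at a prescribed scale.

Several ingredients come from earlier work. The use of disjoint grids at different coordinates is taken from Meyerovitch's brickwall covers \cite{Mey}. Our greedy coverings follow Ornstein and Weiss \cite{OW}. Perturbing a function along a tower is the method of \cite{GT14,GQS}, and markers which sweep out only part of the space appear in \cite{Gut}. The inverse limit argument in Section 4 is modelled on Freudenthal's expansion of a compactum into polyhedra \cite{Eng}. Open towers are also the theme of the very recent preprint \cite{OTD}. We know that paper only from excerpts, and claim no priority for Theorem \ref{tower} to the extent that the two overlap.

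The paper is arranged as follows. Section 2 contains the Rokhlin lemma. In Section 3 we use it to turn a dimension bound at one scale into a factor which obeys the bound at all scales. Sections 4 and 5 prove Theorems 1 and 2. Appendix A concerns sharpness. In Sections 2--5, $G$ is as in Theorem 1.

\section{A Rokhlin lemma for arbitrary actions}

We start with notation and standard facts. For finite $K,F\subset G$ let
\[
\partial_KF=\{g\in G: Kg\cap F\neq\emptyset,\ Kg\not\subset F\}.
\]
A nonempty finite set $F$ is \textbf{$(K,\delta)$-invariant} if $|\partial_KF|\le\delta|F|$. Limits over $F$, and the symbol $o(|F|)$, refer to $F$ becoming more and more invariant. All norms are supremum norms, and $\clip(y)=\min\{1,\max\{0,y\}\}$.

A \textbf{tiling} with \textbf{shapes} $S_1,\dots,S_r$ is a partition of $G$ into finite sets of the form $S_iz$, called tiles. We assume $e\in S_i$ and fix one representation $S_iz$ of each tile. By \cite{DHZ}, for every $(K,\delta)$ there is a tiling whose shapes are all $(K,\delta)$-invariant. For a fixed tiling, the tiles contained in $F$ cover all but $o(|F|)$ of its points.

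For a bounded real function $\varphi$ on any $G$-set, let $\ocap(\varphi)$ be the supremum of $\mu(\varphi)$ over all $G$-invariant means $\mu$ on the bounded functions. For a subset $E$ put $\ocap(E)=\ocap(1_E)$. Then
\begin{equation}\label{cap}
\limsup_F\ \sup_x\frac1{|F|}\sum_{g\in F}\varphi(gx)\le\ocap(\varphi),
\end{equation}
because an ultralimit of such averages is an invariant mean. We use means to avoid checking measurability.

Let $d$ be the metric on $X$ and $d_F(x,y)=\max_{g\in F}d(gx,gy)$. Let $\widim_\delta(X,d_F)$ be the least order of a finite open cover of $d_F$-mesh less than $\delta$, where the order is the maximal multiplicity minus one. The \textbf{mean dimension} is
\[
\mdim(X)=\sup_{\delta>0}\lim_F\frac{\widim_\delta(X,d_F)}{|F|};
\]
the limit exists by \cite[Theorem 6.1]{LW}. A \textbf{$\delta$-embedding} is a continuous map whose fibers have diameter less than $\delta$. If $(X,d_F)$ has a $\delta$-embedding into a compact metric space $Z$, then $\widim_\delta(X,d_F)\le\dim Z$.

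An \textbf{observable} is a continuous map $f:X\to\R^M$. Write $f^F(x)=(f(gx))_{g\in F}$ and $I_f=f^G$. Let $W_\epsilon(f,F)$ be the least dimension of a compact semialgebraic set $Z\subset(\R^M)^F$ for which there is a continuous map $\psi:X\to Z$ with $\|\psi-f^F\|<\epsilon$. Put
\[
\mdim_\epsilon(f)=\limsup_F\frac{W_\epsilon(f,F)}{|F|}.
\]
Compact semialgebraic sets are homeomorphic to polyhedra, and polynomial maps do not raise their dimension \cite{BCR}. Clearly $W_\epsilon(f,Fg)=W_\epsilon(f,F)\le M|F|$. Also, $W_\epsilon$ is subadditive under disjoint unions of sets and under concatenation of observables, and it does not increase when $f$ is pulled back by a continuous equivariant map.

\begin{Lemma}\label{basic}
\textup{(1)} For every observable $f$ and every $\epsilon>0$, $\mdim_\epsilon(f)\le\mdim(X)$.

\textup{(2)} Suppose that for every $\delta>0$ there are an observable $f$, a number $\epsilon>0$ and a nonempty finite $L\subset G$ such that $\mdim_\epsilon(f)\le\rho$ and
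\[
\|f^L(x)-f^L(y)\|<2\epsilon\implies d(x,y)<\delta.
\]
Then $\mdim(X)\le\rho$.
\end{Lemma}

\begin{proof}
(1) Take $\delta$ such that $d(x,y)<\delta$ implies $\|f(x)-f(y)\|<\epsilon$. Take a cover realizing $\widim_\delta(X,d_F)$, a subordinate partition of unity $(\varphi_U)$ and points $x_U\in U$. Use the map $\psi=\sum_U\varphi_Uf^F(x_U)$.

(2) A map $\psi$ realizing $W_\epsilon(f,LF)$ is a $\delta$-embedding of $(X,d_F)$, and $|LF|=|F|+o(|F|)$.
\end{proof}

It follows that $\mdim(X)=\sup_{f,\epsilon}\mdim_\epsilon(f)$. It also follows that mean dimension is subadditive under countable products, and that a bound $\mdim\le\rho$ passes to inverse limits.

\begin{Lemma}\label{usc}
Let $f$ be an observable on $X$ and let $X'$ be a subsystem with $\mdim_\epsilon(f|_{X'})<\rho$. There is an open set $O\supset X'$ such that $\mdim_\epsilon(f|_{X''})<\rho$ for every subsystem $X''\subset O$.
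\end{Lemma}

\begin{proof}
Choose $\rho'<\rho$ and a tiling with $W_\epsilon(f|_{X'},S_i)\le\rho'|S_i|$ for all $i$, realized by maps $\psi_i:X'\to Z_i$. Since $Z_i$ is a polyhedron, $\psi_i$ extends to a $Z_i$-valued map on a neighborhood $O$ of $X'$. Shrink $O$ so that $\psi_i$ is still within $\epsilon$ of $f^{S_i}$ at every point. Then $W_\epsilon(f|_{X''},F)\le\rho'|F|+o(|F|)$ by subadditivity.
\end{proof}

A \textbf{tower} with shapes $S_1,\dots,S_r$ on a system $\Omega$ is a continuous map $t=(t_i):\Omega\to[0,1]^r$ such that, for each $p\in\Omega$, at most one pair $(i,s)$ with $s\in S_i$ satisfies $t_i(s^{-1}p)>0$. Thus the \textbf{blocks} $S_iz$ with $t_i(zp)>0$ are pairwise disjoint. The \textbf{coverage} of $t$ is
\[
c(p)=\sum_i\sum_{s\in S_i}t_i(s^{-1}p)\in[0,1].
\]
For a finite set $K\ni e$, the set $\Def_K(t)$ of \textbf{defects} consists of those $p$ for which $k\mapsto c(kp)$ is neither identically $0$ nor identically $1$ on $K$.

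\begin{Theorem}\label{tower}
Fix a tiling with shapes $S_1,\dots,S_r$, a finite set $K\ni e$, $M\in\N$ and $0<\theta<1$. There are a system $\Omega$ and a tower $t$ on $\Omega$ with these shapes such that:
\begin{enumerate}
\item $\ocap(\Def_K(t))<\theta$;
\item for every system $X$, every observable $h:X\to\R^M$ and every $\epsilon>0$, there is a continuous equivariant map $\kappa:X\to\Omega$ with
\[
\mdim_\epsilon\big((1-c\circ\kappa)\,h\big)<\theta.
\]
\end{enumerate}
\end{Theorem}

It will be important that $\Omega$ and $t$ do not depend on $\epsilon$.

\begin{proof}[Outline of the proof]
We round the values of $h$ in a finite window, using a different grid at each position. Where the rounding is ambiguous at many positions, we place a marker. One value is ambiguous for at most one position, so the markers are sparse. Each marker claims some tiled regions, and a selection rule settles the conflicts between claims. The marked windows are then almost covered by blocks, while on the other windows the rounding has small dimension.
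\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
\textbf{Part 1. Parameters.} Put
\[
\gamma=\frac{\theta}{4M},\qquad \eta=\frac{\gamma\theta}{8},\qquad C=\frac M\eta,\qquad \xi=\frac{\theta}{32M},\qquad K_1=\bigcup_iS_iS_i^{-1}K,
\]
and fix an integer $n\ge C/\xi$. By Lemma \ref{selection} below and \eqref{cap}, there are a rule $\sel$, choosing an element $\sel(B)\in B$ from each nonempty finite $B\subset G$, and a nonempty finite $Q\subset G$ with the following property. Call $B$ \textbf{stable} if $\sel(kB)=k\sel(B)$ for all $k\in K_1$. Then
\begin{equation}\label{stable}
\#\{q\in Q: qB\text{ is not stable}\}\le\xi|Q|\qquad\text{whenever }1\le|B|\le n.
\end{equation}

Let $L=K_1\cup Q$. Take a nonempty finite union of tiles $P$ with $|\partial_LP|\le\xi|P|/C$. Take $g_1,\dots,g_n\in G$ such that the sets $Pg_j$ are pairwise disjoint, and let $\Phi$ be their union. Define
\[
\Omega=\Big\{p\in[0,1]^G:\ \#\{g\in A:p_g>0\}\le C\frac{|\Phi A|}{|\Phi|}\text{ for every finite }A\subset G\Big\}.
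\]
This set is closed and shift invariant. Averaging over more and more invariant sets $A$ gives $\ocap\{p_e>0\}\le C/|\Phi|=C/(n|P|)$. Put
\[
a(p)=\max_{1\le j\le n}\clip\big(n\,(g_j^{-1}p)_e-j+1\big).
\]
The set $\{a>0\}$ is covered by $n$ translates of $\{p_e>0\}$. The set $\{0<a<1\}$ is covered by one translate of each of the disjoint sets $\{j-1<np_e<j\}$. Hence
\begin{equation}\label{sparse}
\ocap\{a>0\}\le\frac C{|P|},\qquad \ocap\{0<a<1\}\le\frac{C}{n|P|}\le\frac{\xi}{|P|}.
\end{equation}

\textbf{Part 2. The tower.} Let
\[
B(p)=\{s\in P: a(s^{-1}p)>1/2\},\qquad \nu(p)=\min_{s\in P}|2a(s^{-1}p)-1|.
\]
For $s\in P$, set $o_s(p)=\nu(p)$ if $B(p)\ne\emptyset$ and $\sel(B(p))=s$, and set $o_s(p)=0$ otherwise. These functions are continuous, because $B$ is locally constant where $\nu>0$. At each point at most one of them is positive. For a tile $\tau=S_iz\subset P$ put
\[
t_\tau(p)=\min_{s\in S_i}o_{sz}(sp),
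\]
and let $t_i$ be the sum of the $t_\tau$ over the tiles $\tau\subset P$ of shape $S_i$. If $s\in S_i$ and $t_\tau(s^{-1}p)>0$, then $o_{sz}(p)>0$. This determines $sz\in P$, hence $\tau$ and $s$. So $t$ is a tower.

\textbf{Part 3. The defects.} Call $p$ \textbf{regular} if $a(s^{-1}p)\in\{0,1\}$ for all $s\in L^{-1}P$ and $a(s^{-1}p)=0$ for all $s\in\partial_LP$. We have $|L^{-1}P|\le|P|+|\partial_LP|\le2|P|$. So by \eqref{sparse} the set $E_0$ of irregular points has capacity at most $3\xi$. If $p$ is regular and $a(s^{-1}p)>0$, then $Ls$ is contained in $P$ or disjoint from it. Therefore
\begin{equation}\label{regular}
B(lp)=lB(p)\quad\text{and}\quad\nu(lp)=1\qquad(p\notin E_0,\ l\in L).
\end{equation}

By \eqref{sparse}, every invariant mean of $|B(p)|$ is at most $C$. So $E_1=\{p:|B(p)|>n\}$ has capacity at most $\xi$. Let $E_2$ be the set of $p\notin E_1$ for which $B(p)$ is nonempty and not stable. By \eqref{stable} and \eqref{regular},
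\[
\frac1{|Q|}\sum_{q\in Q}1_{E_2}(qp)\le\xi+1_{E_0}(p),
\]
so $\ocap(E_2)\le4\xi$. Thus $E=E_0\cup E_1\cup E_2$ has capacity at most $8\xi<\theta$.

Let $p\notin E$ and $k\in K$. If $B(p)=\emptyset$, then $B(kp)=\emptyset$ and $c(kp)=0$. Otherwise put $s_0=\sel(B(p))$. By stability and \eqref{regular}, $o_{k's_0}(k'p)=1$ for all $k'\in K_1$. Write $ks_0=s_1z$, where $\tau=S_iz\subset P$ is a tile and $s_1\in S_i$. Taking $k'=ss_1^{-1}k$ for $s\in S_i$, we get $t_\tau(s_1^{-1}kp)=1$, so $c(kp)=1$. Hence $\Def_K(t)\subset E$, which proves (1).

If $p_e=1$, then $a(g_jp)=1$ for all $j$, so $B(gp)\neq\emptyset$ for all $g\in\Phi$. We have therefore also shown that
\begin{equation}\label{covered}
p_e=1,\quad g\in\Phi,\quad gp\notin E\quad\implies\quad c(gp)=1.
\end{equation}

\textbf{Part 4. The markers.} Let $X$, $h=(h_1,\dots,h_M)$ and $\epsilon$ be given. Choose pairwise disjoint nondegenerate closed intervals $J'_g\subset(0,\epsilon/2)$ for $g\in\Phi$, and put $J_g=J'_g+(\epsilon/2)\Z$. Let $q_g:\R\to\R$ be the continuous function which maps each component of $\R\setminus J_g$ to its midpoint and is affine on each component of $J_g$. Then $|q_g(y)-y|\le\epsilon/2$. Take continuous functions $\chi_g:\R\to[0,1]$ with pairwise disjoint supports and $\chi_g=1$ on $J_g$. Define
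\[
\beta(x)=\sum_{g\in\Phi}\sum_{l=1}^M\chi_g(h_l(gx)),\qquad
\kappa(x)_z=\clip\Big(\frac{\beta(zx)}{\eta|\Phi|}-1\Big).
\]
Since $\sum_g\chi_g\le1$, we have $\sum_{z\in A}\beta(zx)\le M|\Phi A|$ for every finite $A$. As $\kappa(x)_z>0$ forces $\beta(zx)>\eta|\Phi|$, it follows that $\kappa(X)\subset\Omega$.

\textbf{Part 5. The uncovered part.} Given a finite $F\subset G$, choose $z_1,\dots,z_N\in F$ successively, for as long as possible, so that each $\Phi z_j$ contains at least $\gamma|\Phi|$ points of $F$ not in the earlier translates. Then $N\le|F|/(\gamma|\Phi|)$. Put $F_0=F\setminus\bigcup_j\Phi z_j$. We have $|\Phi z\cap F_0|<\gamma|\Phi|$ for all $z\in F$, and summing over $z$ gives $|F_0|\le\gamma|F|+o(|F|)$.

For each $w\in F\setminus F_0$ fix a representation $w=gz_j$ with $g\in\Phi$, and set
\[
\psi(x)_{w,l}=\big(1-c(w\kappa(x))\big)\,q_g(h_l(wx)).
\]
For $w\in F_0$ use the same formula without $q_g$. Then $\psi$ is continuous and within $\epsilon/2$ of $((1-c\circ\kappa)h)^F$.

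The coordinate $\psi(x)_{w,l}$ belongs to a finite set independent of $x$, except in three cases:
\begin{itemize}
\item $w\in F_0$;
\item $w\kappa(x)\in E$;
\item $w=gz_j\notin F_0$, $w\kappa(x)\notin E$, $c(w\kappa(x))=0$ and $h_l(wx)\in J_g$.
\end{itemize}
In the third case \eqref{covered} gives $\kappa(x)_{z_j}<1$, so $\beta(z_jx)<2\eta|\Phi|$. This case therefore accounts for at most $2\eta|\Phi|N$ coordinates. By \eqref{cap}, $\psi(X)$ lies in a finite union of cubes of dimension at most
\[
\big(M\gamma+8M\xi+2\eta/\gamma\big)|F|+o(|F|)=\tfrac34\theta|F|+o(|F|).
\]
This proves (2).
\end{proof}

It remains to supply the selection rule. This is the only place where we use the absence of finite normal subgroups. For $G=\Z^k$ the lemma is trivial: select the lexicographically least element.

\begin{Lemma}\label{selection}
Let $K\ni e$ be finite, $n\in\N$ and $0<\xi<1$. Let $\mathcal P$ be the set of nonempty subsets of $G$ with at most $n$ elements, on which $G$ acts by left multiplication. One can choose $\sel(B)\in B$ for each $B\in\mathcal P$ so that
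\[
\ocap\{B\in\mathcal P:\sel(kB)\ne k\sel(B)\text{ for some }k\in K\}<\xi.
\]
\end{Lemma}

\begin{proof}
Let $\mu$ be an invariant mean on $\mathcal P$. We first show that $\mu\{B:kB=B\}=0$ for $k\neq e$. Stabilizers have order at most $n$, so we may assume that $k$ has finite order. By Dicman's lemma \cite[14.5.7]{Rob}, a finite conjugacy class of elements of finite order generates a finite normal subgroup. Hence the centralizer $H$ of $k$ has infinite index. For each $B$, the set $\{g:kgB=gB\}$ is a union of at most $n$ cosets $Hz$. If $g_1H,\dots,g_lH$ are distinct, then the sets $g_iHz$ are disjoint, so $|Hz\cap F|\le|F|/l+o(|F|)$ uniformly in $z$. Averaging over $F$ and letting $l\to\infty$ proves the assertion.

Put $\gamma=\xi/(3|K|)$ and take a $(K,\gamma\xi/3)$-invariant set $R$. Call $B$ \emph{free} if the sets $rB$, $r\in R$, are distinct. The free sets have mean $1$. Go through them in a fixed enumeration. \emph{Accept} $B$ if $\sel$ is still undefined on at least $\gamma|R|$ of the sets $rB$. In that case pick $b\in B$, put $\sel(rB)=rb$ on those sets, and say that $B$ \emph{owns} them. At the end define $\sel$ arbitrarily on the sets without an owner.

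For each free $B$, fewer than $\gamma|R|$ of the sets $rB$ have no owner. Averaging over $R$ shows that the ownerless sets have mean at most $\gamma$. For $r\in R$ let $A_r$ consist of the accepted $B$ which own $rB$. The sets $rA_r$ are pairwise disjoint, and each accepted $B$ lies in at least $\gamma|R|$ of the $A_r$. So the accepted sets have mean at most $1/(\gamma|R|)$.

Suppose that all the sets $kB'$, $k\in K$, have owners, and let $B$ be the earliest of these owners. Then $B'=gB$ for some $g$ with $Kg\cap R\neq\emptyset$. If $Kg\subset R$, then $B$ owns every $kB'$, so $\sel(kB')=kgb=k\sel(B')$. Otherwise $g\in\partial_KR$. The exceptional set in the lemma thus has mean at most
\[
|K|\gamma+\frac{|\partial_KR|}{\gamma|R|}\le\frac{2\xi}3.\qedhere
\]
\end{proof}

\section{From one scale to a factor}

If $\mdim_\epsilon(f)$ is small, the factor generated by $f$ may still have large mean dimension, which shows up at finer scales. The next theorem removes it by a perturbation of size comparable to $\epsilon$.

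\begin{Theorem}\label{factor}
Let $f$ be an observable on $X$ with $\mdim_\epsilon(f)<\rho$. There are a factor map $\pi:X\to Y$ with $\mdim(Y)\le\rho$ and an observable $v$ on $Y$ with $\|v\circ\pi-f\|<2\epsilon$.
\end{Theorem}

A \textbf{linear code} is a linear map $\Lambda:(\R^{M'})^L\to\R^M$, where $L\subset G$ is finite. It turns an $\R^{M'}$-valued observable $u$ into the observable $\Lambda u=\Lambda\circ u^L$. This operation is Lipschitz, and a composition of linear codes is a linear code.

\begin{Claim}\label{step}
Suppose $\mdim_\epsilon(f)<\rho$. There are a linear code $\Lambda$ and $\lambda>0$ such that, for every $\epsilon'>0$, some observable $u$ on $X$ satisfies:
\begin{enumerate}
\item[(a)] $\|\Lambda u-f\|<\epsilon$;
\item[(b)] $\mdim_{\epsilon'}(u)<\rho$;
\item[(c)] if $\pi:X\to Y$ is a factor map and $v$ is an observable on $Y$ with $\|v\circ\pi-u\|\le\lambda$, then $\mdim_\epsilon(\Lambda v)<\rho$, computed on $Y$.
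\end{enumerate}
\end{Claim}

\begin{proof}[Proof of Theorem \ref{factor}, assuming Claim \ref{step}]
Put $u_1=f$, $\epsilon_1=\epsilon$ and $A_0=1$. Suppose $\mdim_{\epsilon_j}(u_j)<\rho$, and apply the claim to get $\Lambda_j$ and $\lambda_j$. Let $A_j\ge1$ be a Lipschitz constant for all the codes $\Lambda_i\cdots\Lambda_j$ with $i\le j$. Choose $\epsilon_{j+1}>0$ with
\begin{equation}\label{choice}
A_j\epsilon_{j+1}\le2^{-j-1}\min\{1,\epsilon,\lambda_1,\dots,\lambda_j\},
\end{equation}
and let $u_{j+1}$ be the observable given by the claim for $\epsilon'=\epsilon_{j+1}$.

For $i\le j$ put $u_{i,j}=\Lambda_i\cdots\Lambda_{j-1}u_j$, so that $u_{j,j}=u_j$. By (a), $\|u_{i,j+1}-u_{i,j}\|\le A_{j-1}\epsilon_j$. By \eqref{choice}, the uniform limits $v_i=\lim_ju_{i,j}$ exist and satisfy
\[
v_i=\Lambda_iv_{i+1},\qquad\|v_1-f\|<2\epsilon,\qquad\|v_{i+1}-u_{i+1}\|\le\lambda_i.
\]
Let $Y$ be the image of $X$ under $(I_{v_i})_{i\ge1}$, and regard the $v_i$ as observables on $Y$. By (c), $\mdim_{\epsilon_j}(v_j)<\rho$ on $Y$ for every $j$.

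Given $\delta>0$, there are $j\ge2$ and a finite $L_0\subset G$ such that $d(y,y')<\delta$ whenever $\|v_i^{L_0}(y)-v_i^{L_0}(y')\|\le2^{1-j}$ for all $i\le j$. Now $v_i=\Lambda_i\cdots\Lambda_{j-1}v_j$ and $2A_{j-1}\epsilon_j\le2^{1-j}$. So these inequalities follow from $\|v_j^L(y)-v_j^L(y')\|<2\epsilon_j$ for a suitable finite $L$. Lemma \ref{basic}(2) gives $\mdim(Y)\le\rho$. Take $v=v_1$.
\end{proof}

\begin{proof}[Proof of Claim \ref{step}]
Let $f$ take values in $\R^M$. Choose $\rho'<\rho$, a tiling with shapes $S_i$, and continuous maps $\psi_i:X\to Z_i\subset(\R^M)^{S_i}$, where $Z_i$ is compact and semialgebraic, such that
\[
\dim Z_i\le\rho'|S_i|,\qquad\|\psi_i-f^{S_i}\|<\epsilon.
\]
Put $h=(f,\psi_1,\dots,\psi_r)$ and $K=\bigcup_i(S_i\cup S_i^{-1})$. Take $0<\theta<1$ with $\rho'+(2+M|K|)\theta<\rho$. Apply Theorem \ref{tower} to this tiling, $K$, $\theta$ and the number of coordinates of $h$, obtaining $\Omega$ and $t$. On $X\times\Omega$ define
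\[
U(x,p)=\Big(t(p),\ \big(t_i(p)\psi_i(x)\big)_i,\ (1-c(p))h(x)\Big).
\]
There is a linear code $\Lambda$ with
\begin{equation}\label{code}
(\Lambda U)(x,p)=(1-c(p))f(x)+\sum_i\sum_{s\in S_i}t_i(s^{-1}p)\,\psi_i(s^{-1}x)_s.
\end{equation}
Given $\epsilon'$, take $\kappa$ with $\mdim_{\epsilon'}((1-c\circ\kappa)h)<\theta$, and put $u(x)=U(x,\kappa(x))$. Property (a) holds because \eqref{code} is a convex combination of vectors at distance less than $\epsilon$ from $f(x)$.

For (b), note that the pair $(t_i,t_i\psi_i)$ is zero when $t_i=0$ and lies in $\{1\}\times Z_i$ when $t_i=1$. Otherwise it lies in the cone over $Z_i$, and the point is a defect. At most one $t_i$ is positive at a time. So along $F$ the first two components of $u$ take values in a compact semialgebraic set of dimension at most $\sup_p\sum_{g\in F}\varphi(gp)$, where
\[
\varphi=\rho'\sum_i|S_i|\,1_{\{t_i>0\}}+1_{\Def_K(t)}.
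\]
Every invariant mean satisfies $\sum_i|S_i|\mu\{t_i>0\}=\mu\{c>0\}\le1$. Hence $\ocap(\varphi)\le\rho'+\theta$, and \eqref{cap} gives $\mdim_{\epsilon'}(u)\le\rho'+2\theta<\rho$.

For (c), let $\Sigma=I_U(X\times\Omega)$. This subshift does not depend on $\epsilon'$. Write $\operatorname{pr}(y)=y_e$. We will show that
\begin{equation}\label{sigma}
\mdim_\epsilon\big((\Lambda\operatorname{pr})|_\Sigma\big)<\rho.
\end{equation}
Let $F$ be finite and $y=I_U(x,p)$. For $w\in F$ define $\Psi(y)_w$ as follows. If $w=sz$ lies in a tile $S_iz\subset F$, take the expression \eqref{code} for $(\Lambda U)(wx,wp)$ and replace its first term $(1-c(wp))f(wx)$ by
\[
c(zp)\cdot\big[(1-c(wp))f(wx)\big]+(1-c(wp))\cdot\big[(1-c(zp))\psi_i(zx)_s\big].
\]
For the remaining $o(|F|)$ elements $w$ make no change. The expressions in square brackets are coordinates of $y$, and the values of $c$ are sums of coordinates of $y$. So $\Psi$ is a well defined continuous function on $\Sigma$. The change we made equals
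\[
(1-c(wp))(1-c(zp))\big(\psi_i(zx)_s-f(wx)\big),
\]
so $\|\Psi-(\Lambda\operatorname{pr})^F\|<\epsilon$.

Each tile $S_iz\subset F$ is of one of three kinds.
\begin{itemize}
\item The point $zp$ is a defect. Such tiles contain at most $|K|\theta|F|+o(|F|)$ elements in total.
\item The coverage is $0$ on $Kzp$. Then $\Psi(y)$ restricted to the tile is $\psi_i(zx)\in Z_i$.
\item The coverage is $1$ on $Kzp$. Then each $w$ in the tile lies in a block $S_{i'}z'$ with $t_{i'}(z'p)=1$, and $\Psi(y)_w$ is the corresponding entry of $\psi_{i'}(z'x)\in Z_{i'}$.
\end{itemize}
The tiles of the second kind and the blocks just mentioned are pairwise disjoint subsets of $K^2F$. Only finitely many arrangements of these tiles and blocks are possible. Hence $\Psi(\Sigma)$ lies in a compact semialgebraic set of dimension at most
\[
\rho'|K^2F|+M|K|\theta|F|+o(|F|).
\]
This proves \eqref{sigma}.

Let $B$ be a closed ball containing the closed $1$-neighborhood of the range of $U$. Apply Lemma \ref{usc} to $\Sigma\subset B^G$ and $\Lambda\operatorname{pr}$, obtaining $O$. There is $\lambda\in(0,1]$ such that $O$ contains every configuration within $\lambda$, at all coordinates, of a point of $\Sigma$. For $v$ as in (c) we then have $I_v(Y)\subset O$. As $\Lambda v$ is the pullback of $\Lambda\operatorname{pr}$ by $I_v$, property (c) follows.
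\end{proof}

\section{A universal system for mean dimension}

\begin{Theorem}[=Theorem 1]\label{universal}
For every $D>0$ there is a system $\mathcal U_D$ with $\mdim(\mathcal U_D)=D$ in which every system of mean dimension less than $D$ embeds.
\end{Theorem}

\begin{proof}
\textbf{Part 1. A countable family of models.} Every system embeds in the shift $\mathcal E=([0,1]^\N)^G$. Fix a metric $d$ and a countable base for $\mathcal E$. Let $\mathcal C$ be the countable family of finite unions of closures of basic sets. For $C\in\mathcal C$ put $\Inv(C)=\bigcap_{g\in G}gC$.

Call $(C,n)\in\mathcal C\times\N$ \textbf{admissible} if $\Inv(C)\ne\emptyset$ and there are a system $Y$ with $\mdim(Y)\le D$, a factor map $\alpha:\Inv(C)\to Y$ and a continuous equivariant map $\beta:Y\to\mathcal E$ such that
\[
d(\beta\alpha(x),x)\le2^{-n}\qquad\text{for all }x\in\Inv(C).
\]

We show that for every subsystem $X\subset\mathcal E$ with $\mdim(X)<D$, every open $O\supset X$ and every $n$, there is an admissible pair $(C,n)$ with $X\subset\operatorname{int}C\subset C\subset O$. Let $f(x)$ consist of the first $M$ coordinates of $x_e$. For large $M$ and small $\epsilon$,
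\[
\sup_{g\in G}\|f(gx)-f(gy)\|\le2\epsilon\implies d(x,y)\le2^{-n}.
\]
By Lemmas \ref{basic}(1) and \ref{usc}, there is $C\in\mathcal C$ with $X\subset\operatorname{int}C\subset C\subset O$ and $\mdim_\epsilon(f|_{\Inv(C)})<D$. Apply Theorem \ref{factor} to $\Inv(C)$, obtaining $\alpha$, $Y$ and $v$. Clip the coordinates of $v$ to $[0,1]$ and append zeros, obtaining $v':Y\to[0,1]^\N$. The map $\beta=I_{v'}$ is as required.

Enumerate the admissible pairs as $(C_a,n_a)$, $a\in\N$, and fix $Y_a,\alpha_a,\beta_a$ for each. Write $a\prec b$ if $a<b$ and $\beta_b(Y_b)\subset\Inv(C_a)$. In this case put $p_{ab}=\alpha_a\beta_b:Y_b\to Y_a$.

\textbf{Part 2. Inverse limits of models.} Let $X\subset\mathcal E$ have $\mdim(X)<D$. We construct $a_1\prec a_2\prec\cdots$, with $X\subset\operatorname{int}C_{a_j}$ and $n_{a_j}\ge j$, such that $X$ embeds in $\varprojlim Y_{a_j}$.

Take $a_1$ from Part 1. Suppose that $a_1,\dots,a_j$ are chosen. For $i\le j$ let $q_{ij}:\Inv(C_{a_j})\to Y_{a_i}$ be $\alpha_{a_j}$ followed by the bonding maps. Take an open $O\supset X$ with $\overline O\subset\operatorname{int}C_{a_j}$. Choose $n>j$, larger than $n_1,\dots,n_{a_j}$, such that:
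\begin{itemize}
\item the closed $2^{-n}$-neighborhood of $O$ lies in $C_{a_j}$;
\item for $i\le j$, the maps $q_{ij}$ and $\beta_{a_i}q_{ij}$ send points at distance at most $2^{-n}$ to points at distance at most $2^{-j}$.
\end{itemize}
Let $a_{j+1}$ index the pair given by Part 1 for $O$ and $n$. Then $a_{j+1}>a_j$. The image of $\beta_{a_{j+1}}$ is an invariant subset of $C_{a_j}$, so $a_j\prec a_{j+1}$.

We have $q_{i,j+1}=q_{ij}\beta_{a_{j+1}}\alpha_{a_{j+1}}$, which on $X$ is within $2^{-j}$ of $q_{ij}$. Hence $q_{ij}|_X$ converges uniformly as $j\to\infty$ to an equivariant map $\iota_i:X\to Y_{a_i}$. These maps are compatible with the bonding maps. Moreover
\[
d(\beta_{a_i}\iota_i(x),x)\le2^{-i}+\sum_{j\ge i}2^{-j}\longrightarrow0\qquad(i\to\infty).
\]
So $(\iota_i)_i$ embeds $X$ in the inverse limit.

\textbf{Part 3. Assembling the inverse limits.} Let $\widehat Y$ be the one-point compactification of $\bigsqcup_aY_a$, with $G$ fixing $\infty$. Let $\mathcal U_D\subset\widehat Y^\N$ consist of the sequences $(y_j)$ such that, for each $j$, either $y_{j+1}=\infty$, or
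\[
y_{j+1}\in Y_b\quad\text{and}\quad y_j=p_{ab}(y_{j+1})\quad\text{for some }a\prec b.
\]
This set is invariant. It is closed because each $Y_b$ is clopen and each $b$ has finitely many predecessors. By Part 2 it contains every system of mean dimension less than $D$.

Recording which $Y_a$ contains each $y_j$ defines a continuous $G$-invariant map from $\mathcal U_D$ to the zero-dimensional compact space $(\N\cup\{\infty\})^\N$. Each nonempty fiber is a point, a copy of some $Y_a$, or an inverse limit of such systems. So each fiber has mean dimension at most $D$.

Let $f$ be an observable on $\mathcal U_D$, and let $\epsilon>0$ and $\rho>D$. By Lemmas \ref{basic}(1) and \ref{usc}, each fiber has a clopen invariant neighborhood on which $\mdim_\epsilon(f)<\rho$. By compactness, $\mathcal U_D$ is a finite disjoint union of clopen subsystems with this property. On such a union, $W_\epsilon(f,F)$ is the maximum of its values on the pieces. Thus $\mdim_\epsilon(f)<\rho$, and we conclude that $\mdim(\mathcal U_D)\le D$.

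Finally, every nonnegative real number is the mean dimension of some $G$-action \cite{Dou}. Hence $\mdim(\mathcal U_D)=D$.
\end{proof}

\section{An embedding result involving a factor of small mean dimension}

We need the following general position lemma.

\begin{Lemma}[{\cite[Lemma 2.1]{GT14}}]\label{GT}
Let $(X,d)$ be a compact metric space and $f:X\to[0,1]^n$ a continuous map such that $d(x,y)<\delta'$ implies $\|f(x)-f(y)\|<\delta$. If $\widim_{\delta'}(X,d)<n/2$, then there is a $\delta'$-embedding $\Psi:X\to[0,1]^n$ with $\|\Psi-f\|<\delta$.
\end{Lemma}

\begin{Theorem}[=Theorem 2]\label{stableLT}
Let $\mdim(X)<m/2$ and $\eta>0$. There is a factor map $\pi:X\to Y$ with $\mdim(Y)<\eta$ such that the set of $f\in C(X,[0,1]^m)$ for which $I_f\times\pi$ is an embedding is a dense $G_\delta$.
\end{Theorem}

\begin{Claim}\label{onescale}
For every $f\in C(X,[0,1]^m)$ and $\delta,\rho>0$, there are a factor map $\pi:X\to Y$ with $\mdim(Y)\le\rho$ and $f'\in C(X,[0,1]^m)$ with $\|f'-f\|<\delta$, such that $I_{f'}\times\pi$ is a $\delta$-embedding.
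\end{Claim}

\begin{proof}[Proof of Theorem \ref{stableLT}, assuming Claim \ref{onescale}]
Let $(f_i)_{i\ge1}$ be dense in $C(X,[0,1]^m)$. For $i,j\ge1$ apply the claim to $f_i$ with $\delta=1/j$ and $\rho=2^{-i-j-1}\eta$, obtaining $\pi_{ij}$ and $f_{ij}$. Let $\pi=(\pi_{ij})_{i,j}$ and $Y=\pi(X)$. Then $\mdim(Y)\le\eta/2$.

For each $n$, the set of $f$ for which $I_f\times\pi$ is a $(1/n)$-embedding is open by compactness. It is dense because it contains $f_{ij}$ for all $i$ and all $j\ge n$. The Baire category theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Claim \ref{onescale}]
Choose $\delta'\le\delta$ such that $d(x,y)<\delta'$ implies $\|f(x)-f(y)\|<\delta$. Choose a tiling with $\widim_{\delta'}(X,d_{S_i})<m|S_i|/2$ for all $i$. By Lemma \ref{GT} there are $\delta'$-embeddings
\[
\Psi_i:(X,d_{S_i})\to([0,1]^m)^{S_i}\qquad\text{with}\qquad\|\Psi_i-f^{S_i}\|<\delta.
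\]
Take an observable $h$ such that $\|h(x)-h(y)\|<1$ implies $d(x,y)<\delta$. Take $\epsilon>0$ with
\[
16\epsilon\Big(1+\|h\|\sum_i|S_i|\Big)<1.
\]

Apply Theorem \ref{tower} with $K=\{e\}$ and $\theta<\rho/2$. Pull $t$ and $c$ back to $X$ by the map $\kappa$ associated with $h$ and $\epsilon$. The vector $t(x)$ has at most one entry outside $\{0,1\}$, and none unless $\kappa(x)$ is a defect. So $u=(t,(1-c)h)$ satisfies $\mdim_\epsilon(u)\le2\theta<\rho$. Theorem \ref{factor} gives a factor map $\pi:X\to Y$ with $\mdim(Y)\le\rho$ and
\begin{equation}\label{fiber}
\pi(x)=\pi(y)\implies\|u(gx)-u(gy)\|<4\epsilon\quad\text{for all }g\in G.
\end{equation}

Let $t_i'=\min\{1,2t_i\}$. This is again a tower; let $c'$ be its coverage. Put
\[
f'(x)=(1-c'(x))f(x)+\sum_i\sum_{s\in S_i}t'_i(s^{-1}x)\,\Psi_i(s^{-1}x)_s.
\]
This is a convex combination, so $f'\in C(X,[0,1]^m)$ and $\|f'-f\|<\delta$. Moreover $(f')^{S_i}(x)=\Psi_i(x)$ whenever $t_i(x)\ge1/2$. Suppose that $\pi(x)=\pi(y)$ and $I_{f'}(x)=I_{f'}(y)$.

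\textbf{Case 1: $c(x)\ge3/4$.} Then $t_i(s^{-1}x)\ge3/4$ for some $i$ and $s\in S_i$. By \eqref{fiber}, $t_i(s^{-1}y)\ge1/2$. Hence $\Psi_i(s^{-1}x)=\Psi_i(s^{-1}y)$, and
\[
d(x,y)\le d_{S_i}(s^{-1}x,s^{-1}y)<\delta.
\]

\textbf{Case 2: $c(x)<3/4$.} By \eqref{fiber}, $|c(x)-c(y)|\le4\epsilon\sum_i|S_i|$. Therefore
\[
\tfrac14\|h(x)-h(y)\|\le(1-c(x))\|h(x)-h(y)\|\le4\epsilon+|c(x)-c(y)|\,\|h\|<\tfrac14,
\]
and again $d(x,y)<\delta$.
\end{proof}

Corollary \ref{cor} follows by embedding $Y$ in $\mathcal U_\eta$.

We leave two questions open. We do not know whether Theorem 1 holds for all amenable groups with nontrivial finite normal subgroups. Nor do we decide whether the factor $\mathcal U_\eta$ in Corollary \ref{cor} can always be dropped for free minimal actions. By \cite{DL} it cannot be dropped for free actions in general.

\appendix
\section{Sharpness of the two theorems}

Here $G$ is any countably infinite amenable group. First we show that ``less than $D$'' cannot be replaced by ``at most $D$'' in Theorem 1. In particular, the systems of mean dimension zero have no universal member.

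\begin{Proposition}
Let $D\ge0$ be an integer and let $V$ be a system with $\mdim(V)\le D$. Some system $X$ with $\mdim(X)\le D$ does not embed in $V$.
\end{Proposition}

\begin{proof}
Let $K_1\subset K_2\subset\cdots$ be nonempty finite sets with $|K_j|\to\infty$. Let $R_j\subset G$ be maximal such that the sets $K_jr$, $r\in R_j$, are pairwise disjoint. Then $K_j^{-1}K_jR_j=G$, so $|R_j\cap F|\ge|F|/|K_j|^2-o(|F|)$. We can therefore choose finite sets $F_j$ with
\begin{equation}\label{small}
\widim_{1/j}(V,d_{F_j})<D|F_j|+|R_j\cap F_j|.
\end{equation}
Let $X_0\subset[0,1]^G$ be the smallest subsystem containing, for each $j$, all configurations supported in $R_j\cap F_j$. For every $j$ and $F$, each point of $X_0$ has at most
\[
\max\big\{|F_1|,\dots,|F_j|,\ |K_jF|/|K_j|\big\}
\]
nonzero coordinates in $F$. So $\mdim(X_0)=0$, and $X=\mathcal S_D\times X_0$ has mean dimension at most $D$. Here $\mathcal S_0$ is a point.

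Give $X$ a metric with $d(x,y)\ge\|x_e-y_e\|$. It contains a coordinate cube of dimension $D|F_j|+|R_j\cap F_j|$ supported in $F_j$. By Lebesgue's covering theorem, $\widim_1(X,d_{F_j})$ is at least this number. An embedding in $V$ would give $\widim_1(X,d_{F_j})\le\widim_{1/j}(V,d_{F_j})$ for large $j$, contradicting \eqref{small}.
\end{proof}

For Theorem 2 we use the tripod obstruction of Lindenstrauss and Tsukamoto \cite{LT}. Let $T$ be three unit segments glued at a common endpoint, with the path metric. Powers of $T$ carry the supremum metric.

\begin{Proposition}\label{tripod}
Let $N$ be a finite normal subgroup of $G$, possibly trivial, and let $X=(T^r)^{G/N}$ with the shift action. If $X$ embeds in $\mathcal S_m\times V$, then $2r\le m+2|N|\mdim(V)$.
\end{Proposition}

\begin{proof}
Consider the pairs in $T\times T$ in which one point is the tip of a leg and the other lies on one of the other two closed legs. They form a circle, on which exchanging the two points is the antipodal map. Since $T$ is contractible, we obtain a map $\gamma$ from the unit disc to $T$ with $d(\gamma(z),\gamma(-z))\ge1$ for $|z|=1$. The boundary of a product of $l$ discs is a sphere of dimension $2l-1$. So by the Borsuk--Ulam theorem, every continuous map $T^l\to\R^{2l-1}$ identifies two points at distance at least $1$.

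Write the embedding as $I_f\times\pi$. By compactness there are a finite $L\ni e$ and $\delta>0$ such that $f^L(x)=f^L(y)$ and $d(\pi(x),\pi(y))<\delta$ together imply $d(x_N,y_N)<1$. Let $F$ be an increasingly invariant union of $n$ cosets of $N$. As $N$ acts trivially on $X$, the map $f^{LF}$ takes values in a linear space of dimension $mn+o(n)$. Also, $(V,d_F)$ has a $\delta$-embedding into a Euclidean space of dimension $2\widim_\delta(V,d_F)+1$.

Restrict these maps to the copy of $T^{rn}$ in $X$ obtained by fixing the coordinates outside $F/N$. We get a map into a Euclidean space of dimension at most $(m+2|N|\mdim(V))n+o(n)$ which identifies no two points at distance at least $1$. This dimension must be at least $2rn$.
\end{proof}

The system $X$ in Proposition \ref{tripod} has mean dimension at most $r/|N|$. Take $N$ trivial and $m=2r-1$. Then $\mdim(X)\le(m+1)/2$, but $X$ does not embed in $\mathcal S_m\times V$ when $\mdim(V)<1/2$. So $m/2$ in Theorem 2 cannot be replaced by $cm$ for any constant $c>1/2$.

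Now take $N$ nontrivial, $r=2$ and $m=3$. Then $\mdim(X)\le1<m/2$, but there is no embedding when $\mdim(V)<1/(2|N|)$. Thus the conclusion of Theorem 2 holds for a countably infinite amenable group if and only if the group has no nontrivial finite normal subgroup.

\end{document}
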